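# Lebesgue's universal covering problem in high dimensions, and a new upper bound for Borsuk's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the least volume of a universal cover in $\mathbb R^n$ is the volume of Jung's ball times $\exp(-(\frac12+o(1))\sqrt{n\log n})$. An explicit convex body attains this, and no measurable cover does better. We also show that every bounded subset of $\mathbb R^n$ of positive diameter can be partitioned into $2^{n/4+O(\sqrt n)}$ parts of smaller diameter. This improves exponentially on Schramm's bound of 1988.

## 1. Introduction

A *universal cover* in $\mathbb R^n$ is a set containing a congruent copy of every set of diameter at most 1. Let $\Lambda_n$ be the infimum of the volumes of convex universal covers, and let $\Lambda_n^*\le\Lambda_n$ be the infimum over measurable ones.

Lebesgue asked for $\Lambda_2$ in 1914. Following Pál, Sprague and Hansen, Baez, Bagdasaryan and Gibbs [BBG] proved $\Lambda_2\le 0.8441153$, and Gibbs [G] lowered this to $0.8440935944$. The lower bound $0.832$ of Brass and Sharifi [BS] has been raised to $0.8344$ by Mishra [Mi]. For $n=3$ see Chen [C].

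By Jung's theorem, the ball $J_n$ of radius $\sqrt{n/(2n+2)}$ is a universal cover. For large $n$, the best previous covers I know of are $J_n$ and truncations such as Lassak's [La], which saves at most a factor 2. Arman, Bondarenko, Prymak and Radchenko [ABPR] proved
$$\Lambda_n^*\ge \exp\Big(-\sqrt{\tfrac54\, n\log n}-O\big(\sqrt{n/\log n}\big)\Big)\operatorname{Vol}(J_n),$$
and remarked that $\frac54$ can be replaced by $\frac34$ for convex covers. We improve both the upper and the lower bound, and the new bounds match.

**Theorem 1.** *Both $\Lambda_n$ and $\Lambda_n^*$ are of the form*
$$\operatorname{Vol}(J_n)\,\exp\Big(-\tfrac12\sqrt{n\log n}+O\big(\sqrt{n/\log n}\,\log\log n\big)\Big).$$

The classical application of universal covers is to Borsuk's problem. Let $b(n)$ be the least number such that every set of diameter 1 in $\mathbb R^n$ can be partitioned into $b(n)$ parts of smaller diameter. Kahn and Kalai [KK] showed that $b(n)\ge 1.2^{\sqrt n}$ for large $n$, and the base is now $1.37$ [AKKR]. The best known asymptotic upper bound is
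$$b(n)\le(\sqrt{3/2}+o(1))^n=(1.2247\ldots+o(1))^n,$$
due to Schramm [S], with another proof by Bourgain and Lindenstrauss [BL].

Partitioning a universal cover cannot improve this bound [ABPR]. However, the principle behind our cover does improve it. The principle is that, after a suitable choice of centre, a one-sided bound on inner products forces small Gaussian width.

**Theorem 2.** *We have $b(n)\le 2^{n/4+O(\sqrt n)}=(1.1892\ldots+o(1))^n$. The same number of directions suffices to illuminate any body of constant width in $\mathbb R^n$.*

Both theorems are asymptotic, and we do not improve the planar bounds. Sections 3 and 4 prove the two halves of Theorem 1. Section 5 proves Theorem 2 and can be read independently.

## 2. Notation and tools

Throughout, $n$ is sufficiently large, $\ell=\log n$, and $C,c>0$ are absolute constants that may change from line to line. The unit ball $B\subset\mathbb R^n$ has volume $\omega_n$. The letter $g$ denotes a standard Gaussian vector, and
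$$w(Y)=\mathbb E\sup_{y\in Y}\langle g,y\rangle$$
is the Gaussian width, with $w(\emptyset)=0$. For matrices, $\|\cdot\|$ is the operator norm and $|\cdot|$ is the Hilbert–Schmidt norm.

**In Sections 3 and 4 we rescale so that the sets to be covered have diameter at most $\sqrt2$.** Jung's ball then has volume between $e^{-1/2}\omega_n$ and $\omega_n$.

We use the following known results.

**(T1)** (Sudakov–Fernique; [AT, Theorem 2.2.3].) If two bounded Gaussian processes have the same means and $\mathbb E(X_s-X_t)^2\le \mathbb E(Y_s-Y_t)^2$ for all $s,t$, then $\mathbb E\sup X\le\mathbb E\sup Y$. In particular, linear contractions do not increase $w$.

**(T2)** (Bizeul and Klartag [BK, Corollary 1.7], which includes a bound of E. Milman.) If the uniform measure on a convex body $K\subset\mathbb R^n$ has mean $0$ and covariance $I$, then $w(K)\,w(K^\circ)\le Cn\ell^3$, where $K^\circ$ is the polar body.

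**(T3)** (Marcus, Spielman and Srivastava [MSS, Theorem 1.4].) Let $v_i$ be finitely many independent, finitely supported random vectors with $\sum\mathbb E v_iv_i^T\preceq I$ and $\mathbb E|v_i|^2\le\delta$. Then $\|\sum v_iv_i^T\|\le(1+\sqrt\delta)^2$ with positive probability. The theorem is stated for $\sum\mathbb E v_iv_i^T=I$; adding short deterministic vectors gives this form.

**(T4)** (Rudelson's inequality; see [T].) For independent bounded random vectors $r_i$ in dimension at most $N$, where $N\ge2$,
$$\mathbb E\Big\|\sum r_ir_i^T\Big\|\le C\Big\|\sum\mathbb E r_ir_i^T\Big\|+C\log N\cdot\mathbb E\max|r_i|^2 .$$

**(T5)** (Concentration; see [Le].) If $F$ is 1-Lipschitz on $(S^{n-1})^N\subset\mathbb R^{nN}$ and has median $M$, then $\mathbb P(|F-M|>s)\le Ce^{-cns^2}$. For $N=1$ the bound $2e^{-(n-2)s^2/2}$ holds.

**(T6)** An $m\times n$ matrix with independent rows uniform on $S^{n-1}$ has norm at most $C(1+\sqrt{m/n}+s)$ with probability at least $1-2e^{-ns^2}$ [V, Theorem 4.6.1]. The least singular value of a $k\times m$ standard Gaussian matrix, $k\le m$, has mean at least $\sqrt m-\sqrt k$ (Gordon; see [DS]).

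## 3. A small convex cover

Put
$$\varepsilon=\sqrt{\frac{\ell-30\log\ell}{n}},\quad d=\lfloor\sqrt n\,\ell^{-3/2}\rfloor,\quad k=\lfloor n\ell^{-8}\rfloor,\quad \tau=\varepsilon+\frac9{\sqrt{n\ell}},\quad R=\ell^2\sqrt\varepsilon .$$
Define a seminorm and a convex function by
$$\|y\|_*^2=\sum_{j>d}\Big(1-\frac dj\Big)y_j^2,\qquad D(y)=\Big(\sum_{j>n-k}(y_j-\tau)_+^2\Big)^{1/2}.$$
With $B'=\sqrt{1+4\varepsilon}\,B$, let
$$\mathcal E=\{y\in B':\|y\|_*^2\le1-\varepsilon\},\qquad S_r=\{y\in B':D(y)\le r\}.$$
Our cover is
$$U=\operatorname{conv}(\mathcal E\cup S_R).$$
Since $\varepsilon n/2=\frac12\sqrt{n\ell}-O(\sqrt{n/\ell}\,\log\ell)$, the upper bound in Theorem 1 follows from Lemma 3 and Proposition 6.

### 3.1 The volume

**Lemma 3.** $\operatorname{Vol}(U)\le\omega_n\exp(-\varepsilon n/2+C\sqrt{n/\ell})$.

*Proof.* We first show that $U\subset\mathcal E\cup S_{2R}$. Let $z=\lambda s+(1-\lambda)e$ with $s\in S_R$, $e\in\mathcal E$ and $\lambda\in[0,1]$. Then
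$$\|z\|_*^2=\lambda\|s\|_*^2+(1-\lambda)\|e\|_*^2-\lambda(1-\lambda)\|s-e\|_*^2\le1-\varepsilon+\lambda\big(5\varepsilon-(1-\lambda)\|s-e\|_*^2\big).$$
If $z\notin\mathcal E$, it follows that $\|z-s\|_*^2=(1-\lambda)^2\|s-e\|_*^2\le5\varepsilon$. The last $k$ weights $1-d/j$ exceed $\frac12$, so $D(z)\le R+\sqrt{10\varepsilon}\le2R$.

We have $\prod_{j>d}(1-d/j)^{-1}=\binom nd$ and $\omega_{n-d}\le n^{d}\omega_n$. Therefore
$$\operatorname{Vol}(\mathcal E)\le4^d\binom nd^{1/2}(1-\varepsilon)^{(n-d)/2}\omega_{n-d}\le\omega_n e^{-\varepsilon n/2+Cd\ell},$$
and $d\ell\le\sqrt{n/\ell}$.

Bounding the density of $g/\sqrt n$ from below on $B'$ and using Stirling's formula gives
$$\operatorname{Vol}(S_{2R})\le C\sqrt n\,\omega_n\,e^{2\varepsilon n}\,\mathbb P\big(D(g/\sqrt n)\le2R\big).$$
On this event, the number of $j>n-k$ with $g_j>\varepsilon\sqrt n+10/\sqrt\ell$ is at most $4R^2n\ell\le4\sqrt n\,\ell^{11/2}$. But this number is binomial with mean at least
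$$ck\,\ell^{-1/2}e^{-\varepsilon^2n/2}\ge c\sqrt n\,\ell^{13/2}.$$
By Chernoff's bound the event has probability at most $\exp(-c\sqrt n\,\ell^{13/2})$. Hence $\operatorname{Vol}(S_{2R})\le\omega_ne^{-\varepsilon n}$. ∎

### 3.2 Choosing the translation

**Lemma 4.** *Every finite nonempty set of diameter at most $\sqrt2$ has a translate $X\subset B'$ such that $Y=\{x\in X:|x|^2\ge1-\varepsilon\}$ satisfies $w(Y)^2\le C\varepsilon n\ell^3$.*

*Proof.* Start with any translate $X$. Let $\theta:\mathbb R^n\to[0,1]$ be continuous, with $\theta(y)=0$ when $|y|^2\le1-2\varepsilon$ and $\theta(y)=1$ when $|y|^2\ge1-\varepsilon$. Put $\delta=\varepsilon/(2n)$ and
$$K_v=\operatorname{conv}\big(\delta B\cup\{\theta(x-v)\,(x-v):x\in X\}\big).$$
The barycentre of $K_v$ depends continuously on $v$.

Recall Minkowski's theorem that $K\subset-nK$ when $K$ has barycentre $0$. Equivalently, the distance from the barycentre to any supporting hyperplane is at least $1/(n+1)$ times the corresponding width. For large $|v|$, the body $K_v$ lies in $\{y:\langle y,v/|v|\rangle\le\delta\}$, and its width in direction $v$ tends to infinity with $|v|$. So its barycentre has negative inner product with $v$. By Brouwer's theorem the barycentre vanishes for some $v$. Translate $X$ so that this $v$ is $0$, and write $K=K_0$.

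If $Y$ is empty we are done. Otherwise let $Y_0=\{x\in X:|x|^2>1-2\varepsilon\}$, and let $p$ be the point of $\operatorname{conv}Y_0$ nearest to $0$. If $p\neq0$, the functional $\langle\cdot,p/|p|\rangle$ is at least $-\delta$ on $K$ and at least $|p|$ on $Y\subset K$. Since $K\subset-nK$, we get $|p|\le n\delta=\varepsilon/2$.

Every $x\in X$ now satisfies $|x|\le\sqrt2+|p|\le2$. For $y\in Y_0$ we have $2\ge|x|^2-2\langle x,y\rangle+1-2\varepsilon$. Averaging over $y$ with weights representing $p$ gives
$$|x|^2\le1+2\varepsilon+2\langle x,p\rangle\le1+4\varepsilon.$$
Thus $X\subset B'$.

The diameter bound gives $\langle y,y'\rangle\ge-2\varepsilon$ for $y,y'\in Y_0$. The same inequality then holds for any two of the points generating $K$, and hence for all $y,y'\in K$. That is,
$$K\subset-2\varepsilon K^\circ.$$
Let $T$ be the positive definite matrix for which $TK$ has covariance $I$. Then $T^{-1}K\subset-2\varepsilon(TK)^\circ$, so (T2) gives $w(TK)\,w(T^{-1}K)\le C\varepsilon n\ell^3$. For $s>0$ the matrix $A=\frac12(sT+s^{-1}T^{-1})$ satisfies $A\succeq I$. By (T1),
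$$w(Y)\le w(K)\le w(AK)\le\tfrac12\big(s\,w(TK)+s^{-1}w(T^{-1}K)\big).$$
Optimizing over $s$ finishes the proof. ∎

### 3.3 Choosing the rotation

The next lemma turns an almost orthonormal system into an exactly orthonormal one, with little effect on its inner products with $Y$. Put $\eta=\ell^{-2}$ and $\tau_0=8/\sqrt{n\ell}$.

**Lemma 5.** *Let $Y\neq\emptyset$ be as in Lemma 4, and let $F$ be a $d$-dimensional subspace. Let $x_1,\dots,x_k\in F^\perp$ be unit vectors with Gram matrix $G\preceq(1+\eta)I$. Then there are $z_1,\dots,z_k\in F^\perp$ such that the vectors $(x_i+z_i)/\sqrt{1+\eta}$ are orthonormal and*
$$\sum_i\big(|\langle z_i,y\rangle|-\tau_0\big)_+^2\le R^2\qquad\text{for all }y\in Y.$$

*Proof.* The matrix $M=(1+\eta)I-G$ satisfies $0\preceq M\preceq2I$ and has diagonal entries $\eta$. Let $H$ be the orthogonal complement of $F+\operatorname{span}(x_i)$. It has dimension $n-o(n)$.

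Let $\Gamma$ be a uniformly random matrix with $k$ orthonormal rows in $H$, and let $z_i$ be the rows of $M^{1/2}\Gamma$. The Gram matrix of the vectors $x_i+z_i$ is $G+M=(1+\eta)I$. It remains to show that $\mathbb Ef(\Gamma)\le R$, where
$$f(\Gamma)=\max_{y\in Y}\operatorname{dist}\big(M^{1/2}\Gamma y,[-\tau_0,\tau_0]^k\big)=\max_{y\in Y,\ |a|\le1}\big(\langle M^{1/2}a,\Gamma y\rangle-\tau_0\|a\|_1\big).$$

We use the standard comparisons of Marcus–Pisier and Chevet. Let $Z$ have $k$ independent standard Gaussian rows in $H$. We may write $Z=(ZZ^T)^{1/2}\Gamma$ with independent factors. By invariance and (T6), $\mathbb E(ZZ^T)^{1/2}=\beta I$ with $\beta\ge\sqrt n/2$. Since $f$ is convex, Jensen's inequality gives $\mathbb Ef(\Gamma)\le\mathbb Ef(Z/\beta)$.

For vectors $u,u',y,y'$ of norm at most $\sqrt2$,
$$|u\otimes y-u'\otimes y'|^2\le4|u-u'|^2+4|y-y'|^2.$$
So by (T1), with independent standard Gaussian vectors $g\in\mathbb R^n$ and $g'\in\mathbb R^k$,
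$$\mathbb Ef(Z/\beta)\le\mathbb E\max_{y,a}\Big(\frac4{\sqrt n}\langle g,y\rangle+\frac4{\sqrt n}\langle M^{1/2}g',a\rangle-\tau_0\|a\|_1\Big).$$
Each coordinate of $M^{1/2}g'$ has variance $\ell^{-2}$. The right side is therefore at most
$$\frac{4w(Y)}{\sqrt n}+\frac4{\ell\sqrt n}\Big(k\,\mathbb E\big(|g_1|-2\sqrt\ell\big)_+^2\Big)^{1/2}\le C\ell^{3/2}\sqrt\varepsilon+\frac4n\le R,$$
where we used $\mathbb E(|g_1|-s)_+^2\le e^{-s^2/2}$. ∎

**Proposition 6.** *$U$ contains a congruent copy of every set $X$ of diameter at most $\sqrt2$.*

*Proof.* The isometries sending a given point into $U$ form a compact set. By the finite intersection property we may assume that $X$ is finite. Translate $X$ as in Lemma 4. The points of $X\setminus Y$ lie in $\mathcal E$ in every orthonormal coordinate system, so assume $Y\ne\emptyset$.

Let $Q$ range over the matrices with $0\preceq Q\preceq I$ and $\operatorname{tr}Q=d$, and let $\mu$ range over the probability measures on $Y$. By the minimax theorem,
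$$\min_Q\max_{y\in Y}\langle(I-Q)y,y\rangle=\max_\mu\min_Q\mathbb E_\mu\langle(I-Q)y,y\rangle .$$

*Case 1: the common value is at most $1-\varepsilon$.* Use an eigenbasis of an optimal $Q$, with eigenvalues $q_1\ge q_2\ge\cdots$. Since $q_j\le\min(1,d/j)$, every $y\in Y$ satisfies $\|y\|_*^2\le\langle(I-Q)y,y\rangle\le1-\varepsilon$. So $X\subset\mathcal E$.

*Case 2: the value exceeds $1-\varepsilon$.* Take an optimal $\mu$. Let $F$ be spanned by eigenvectors for the $d$ largest eigenvalues of $\mathbb E_\mu yy^T$, and let $P$ be the orthogonal projection onto $F^\perp$. Then $\mathbb E_\mu|Py|^2\ge1-\varepsilon$. Since $|y|^2\le1+4\varepsilon$ on $Y$, this has two consequences.

- The $d$ largest eigenvalues sum to at most $5\varepsilon$. Hence $\mathbb E_\mu(Py)(Py)^T\preceq(5\varepsilon/d)I\preceq(C\ell^2/n)I$.
- The event $|Py|^2\ge1-\varepsilon-\varepsilon/\ell$ has $\mu$-probability at least $1/(5\ell+1)$.

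Let $\nu$ be the law of $Py/|Py|$ conditioned on this event. Its second moment matrix is at most $(C\ell^3/n)I$. Put $\alpha=Ck\ell^3/n\le C\ell^{-5}$, and apply (T3) to $k$ independent samples from $\nu$, each divided by $\sqrt\alpha$. We obtain $x_1,\dots,x_k$ in the support of $\nu$ whose Gram matrix has norm at most $(1+\sqrt\alpha)^2\le1+\eta$.

Take $z_i$ from Lemma 5 and put $u_i=-(x_i+z_i)/\sqrt{1+\eta}$. Choose an orthonormal basis whose first $d$ vectors span $F$ and whose last $k$ vectors are the $u_i$. We claim that $X\subset\mathcal E\cup S_R$ in these coordinates.

Let $y\in X$. If $|Py|^2\le1-\varepsilon$, then $y\in\mathcal E$. Otherwise $y\in Y$. Write $x_i=Py'/|Py'|$ with $y'\in Y$ and $|Py'|^2\ge1-\varepsilon-\varepsilon/\ell$. From $|Py-Py'|^2\le2$ we get $\langle Py',y\rangle\ge-\varepsilon-\varepsilon/(2\ell)$, and so
$$\langle x_i,y\rangle\ge-\varepsilon-\varepsilon/\ell\ge-\varepsilon-1/\sqrt{n\ell}.$$
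Hence $(\langle u_i,y\rangle-\tau)_+\le(|\langle z_i,y\rangle|-\tau_0)_+$ for every $i$, and Lemma 5 gives $y\in S_R$. ∎

## 4. The matching lower bound

As in [ABPR], we construct a random set and take a union bound over a net of isometries. Their set consists of independent points, from which the far-apart pairs are deleted. At the radius we need, every point is too far from almost $n$ others, so deletion is not possible. Instead we correct all bad pairs at once by a Lipschitz map.

We use new parameters in this section:
$$\varepsilon=\sqrt{\frac{\ell+30\log\ell}n},\qquad N=\lceil n^{3/2}\ell^4\rceil,\qquad\Delta=n\ell^{-10},\qquad a=4\sqrt{\ell/n}.$$
Note that $\Delta a^2=16\ell^{-9}$ and $Na^3\le C\ell^{11/2}$. Let $\xi$ be a coordinate of a uniform point of $S^{n-1}$. By (T5), $\mathbb P(|\xi|>\varepsilon)\le\Delta/N$. Also by (T5), every odd 1-Lipschitz function $\phi$ on $S^{n-1}$ satisfies
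$$\mathbb P(|\phi|>a)\le n^{-7}.\tag{1}$$

Let
$$\psi(t)=\operatorname{sign}(t)\min\{(|t|-\varepsilon)_+,\,a\}.$$
This function is odd and 1-Lipschitz. Let $x$ be the $N\times n$ matrix with independent rows $x_i$ uniform on $S^{n-1}$. Let $\Psi(x)$ be the $N\times N$ matrix with zero diagonal and off-diagonal entries $\psi(\langle x_i,x_j\rangle)$. The corrected configuration is
$$x'=x-\tfrac12\Psi(x)\,x .$$

Call $x$ *regular* if the following hold, where $C_0$ is a large absolute constant.

- **(a)** For each $i$, at most $2\Delta$ indices $j\ne i$ have $|\langle x_i,x_j\rangle|>\varepsilon$.
- **(b)** Every submatrix formed by at most $4\Delta$ rows of $x$ has norm at most $C_0$.
- **(c)** $\|\Psi(x)\|\le1$.

**Lemma 7.** *$x$ is regular with probability $1-o(1)$.*

*Proof.* By Chernoff's bound, (a) fails with probability at most $Ne^{-\Delta/3}$. Property (b) follows from (T6) with $s=1$, since there are $e^{o(n)}$ such submatrices.

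For (c), let $I$ be a uniformly random set of indices. Then $\Psi$ is four times the average of its blocks $\Psi_{I\times I^c}$, padded with zeros. So it suffices to show that $\mathbb E\|\Psi_{I\times I^c}\|^2=o(1)$, uniformly over fixed $I$.

Condition on $(x_j)_{j\notin I}$. The rows $r_i$ of the block are then independent, with a common second moment matrix $\Sigma$. Expanding $u\mapsto\psi(\langle u,x_j\rangle)$ in spherical harmonics gives
$$\Sigma_{jl}=\sum_{p\text{ odd}}c_pP_p(\langle x_j,x_l\rangle).$$
Here $P_p$ is the Gegenbauer polynomial normalized by $P_p(1)=1$. The coefficients $c_p$ are nonnegative and satisfy
$$\sum_pc_p=\mathbb E\psi(\xi)^2\le\frac{a^2\Delta}N,\qquad c_1=n\big(\mathbb E\,\xi\psi(\xi)\big)^2\le n\Big(\frac{2a^2\Delta}N\Big)^2,$$
where the last inequality uses (1).

Laplace's formula states that $P_p(t)=\mathbb E(t+\mathrm i\sqrt{1-t^2}\,\zeta)^p$, where $\zeta$ is a coordinate of a uniform point of $S^{n-2}$. For $p\ge3$ it gives
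$$|P_p(t)|\le\mathbb E(t^2+\zeta^2)^{3/2}\le C(|t|^3+n^{-3/2}).$$
Put $t_*=\max_{j\ne l}|\langle x_j,x_l\rangle|$. Bounding the terms with $p\ge3$ by their row sums,
$$\|\Sigma\|\le c_1\|x\|^2+\frac{a^2\Delta}N\Big(1+CN\big(t_*^3+n^{-3/2}\big)\Big).$$
We have $\mathbb E\|x\|^2\le CN/n$ by (T6), and $\mathbb Et_*^3\le2a^3$ by (1). The estimate for (a) gives $\mathbb E\max|r_i|^2\le3\Delta a^2$. Applying (T4) conditionally and then taking expectations,
$$\mathbb E\|\Psi_{I\times I^c}\|^2\le C\big((\Delta a^2)^2+\Delta a^2\cdot Na^3+\ell\Delta a^2\big)\le C\ell^{-7/2}.\qquad∎$$

**Lemma 8.** *The map $x\mapsto x'$ is $C$-Lipschitz in the Hilbert–Schmidt norm on the set of regular configurations.*

*Proof.* Let $x,y$ be regular and put $\Theta=\Psi(x)-\Psi(y)$. By (a), every row and column of $\Theta$ has at most $4\Delta$ nonzero entries. Also
$$|\Theta_{ij}|\le|\langle x_i-y_i,x_j\rangle|+|\langle y_i,x_j-y_j\rangle|.$$
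Sum the squares over the support of $\Theta$, taking the first term by rows and the second by columns. By (b) this gives $|\Theta|\le2C_0|x-y|$. Applying (b) to each row of $\Theta y$ gives $|\Theta y|\le C_0|\Theta|$. Finally,
$$\Psi(x)x-\Psi(y)y=\Psi(x)(x-y)+\Theta y,$$
and (c) bounds the first term by $|x-y|$. ∎

**Lemma 9.** *With probability $1-o(1)$, we have $|x_i'|=1+O(\ell^{-4})$ and $|\langle x_i',x_j'\rangle|\le\varepsilon+Ca\ell^{-4}$ for all $i\ne j$.*

*Proof.* Fix $i\ne j$. Condition on the other rows, and assume that they satisfy (b). Define the odd map
$$V(u)=\sum_{l\ne i,j}\psi(\langle u,x_l\rangle)\,x_l .$$
Let $\Omega\subset S^{n-1}$ be the symmetric set on which this sum has at most $2\Delta$ nonzero terms. By (b), on $\Omega$ the map $V$ is $C_0^2$-Lipschitz and $|V|\le C_0a\sqrt{2\Delta}\le\ell^{-4}$.

An odd real Lipschitz function on $\Omega$ extends to an odd function on the sphere with the same constant: take the odd part of a Lipschitz extension. We may therefore apply (1) in one of the variables $x_i,x_j$ with the other fixed. Outside an event of probability $4n^{-7}$, the condition $x_i,x_j\in\Omega$ implies that $t=\langle x_i,x_j\rangle$ satisfies $|t|\le a$ and that
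$$|\langle V(x_i),x_j\rangle|,\quad|\langle x_i,V(x_j)\rangle|,\quad|\langle V(x_i),V(x_j)\rangle|\ \le\ Ca\ell^{-4}.$$
Now $x_i'=x_i-\frac12\psi(t)x_j-\frac12V(x_i)$, and symmetrically for $x_j'$. This gives the claim about norms. Expanding the inner product gives
$$\langle x_i',x_j'\rangle=t-\psi(t)+O(a\ell^{-4}),$$
and $|t-\psi(t)|\le\varepsilon$ because $|t|\le a$.

If $x$ is regular, then for every pair the other rows satisfy (b) and $x_i,x_j\in\Omega$. Since $N^2n^{-7}\to0$, a union bound and Lemma 7 finish the proof. ∎

Next we add independent noise, which lets us treat arbitrary measurable sets. Put $\sigma=1/(\ell\sqrt n)$ and $x_i''=x_i'+\sigma g_i$, with independent standard Gaussian vectors $g_i$. With probability $1-o(1)$, this changes all norms by $O(1/\ell)$ and all inner products between distinct points by $O(1/\sqrt{n\ell})$. So with probability $1-o(1)$ the unit vectors $\theta_i=x_i''/|x_i''|$ satisfy
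$$|\langle\theta_i,\theta_j\rangle|\le\varepsilon':=\varepsilon+C/\sqrt{n\ell}\qquad(i\ne j).$$
Let $\rho=(1-2/n)(1+\varepsilon')^{-1/2}$. Put $z_i=\rho_i\theta_i$, where the $\rho_i$ are independent of each other and of everything else, each distributed as the norm of a uniform point of $\rho B$. Then with probability $1-o(1)$,
$$\operatorname{diam}\{0,z_1,\dots,z_N\}\le\sqrt2\,(1-2/n).\tag{2}$$
The construction commutes with orthogonal maps, so each $z_i$ is uniformly distributed in $\rho B$.

**Lemma 10.** *Let $L=\sqrt{n/\ell}$, and let $A$ be measurable with $\operatorname{Vol}(A)\le e^{-L}\operatorname{Vol}(\rho B)$. Then*
$$\mathbb P(x\text{ is regular and all }z_i\in A)\le C\exp(-cn^2\ell^{3/2}).$$

*Proof.* The probability that $z_i\in A$ given $x_i'=v$ has the form $f(v)=\mathbb E\varphi(v+\sigma g)$ with $0\le\varphi\le1$. We may assume that $\varphi$ is not almost everywhere zero. Then $0<f<1$ everywhere.

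For a unit vector $e$ we have $\sigma\,\partial_e\log f(v)=\mathbb E[\langle g,e\rangle\varphi(v+\sigma g)]/f(v)$. By Jensen's inequality,
$$\exp(s\sigma\,\partial_e\log f)\le e^{s^2/2}/f\qquad\text{for all }s>0.$$
Optimizing over $s$ gives $\sigma|\nabla\log f|\le\sqrt{2\log(1/f)}$. So $h=\sqrt{\log(1/f)}$ is $\sigma^{-1}$-Lipschitz.

Put $F(x)=(\sum_ih(x_i')^2)^{1/2}$. Given $x$, the points $z_i$ are independent, and all lie in $A$ with probability $e^{-F(x)^2}$.

Since $z_i$ is uniform in $\rho B$, we have $\mathbb Ef(x_i')\le e^{-L}$. Thus $\mathbb P(h(x_i')^2<L/2)\le e^{-L/2}$. By Markov's inequality, with probability $1-o(1)$ at least half the indices have $h(x_i')^2\ge L/2$, and then $F\ge\frac12\sqrt{NL}$.

By Lemma 8, $F$ is $C/\sigma$-Lipschitz on the regular configurations. Extend it from that set to a function $\tilde F$ on $(S^{n-1})^N$ with the same Lipschitz constant. By Lemma 7, the median of $\tilde F$ is at least $\frac12\sqrt{NL}$. By (T5), the probability in the lemma is at most
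$$e^{-NL/16}+\mathbb P\big(\tilde F<\tfrac14\sqrt{NL}\big)\le C\exp(-cn\sigma^2NL).$$
Finally, $n\sigma^2NL\ge n^2\ell^{3/2}$. ∎

**Proof of the lower bound in Theorem 1.** Suppose that a measurable set $W$ contains a congruent copy of every set of diameter at most $\sqrt2$, and that $\operatorname{Vol}(W)\le e^{-L}\operatorname{Vol}(\rho B)$.

Let $\delta=1/n$ and $W_0=\{p:p+\delta B\subset W\}$. By comparing volumes, a maximal $\delta/2$-separated subset $\mathcal P$ of $W_0$ has at most $(4n)^n$ points. Let $\mathcal O$ be a $\delta/2$-net of $O(n)$ in the operator norm, of size at most $(Cn)^{n^2}$.

Suppose (2) holds. Then $\{0,z_1,\dots,z_N\}+\delta B$ has diameter at most $\sqrt2$, so some isometry $v\mapsto Ov+p$ maps it into $W$. In particular $p\in W_0$. Choose $O'\in\mathcal O$ and $p'\in\mathcal P$ within $\delta/2$ of $O$ and $p$. Then $O'z_i+p'$ is within $\delta$ of $Oz_i+p$, so it lies in $W$ for every $i$.

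Thus, with probability $1-o(1)$, $x$ is regular and all the $z_i$ lie in one of the at most $e^{Cn^2\ell}$ fixed sets $O'^{-1}(W-p')$. By Lemma 10 this event has probability $o(1)$, a contradiction. Hence every measurable cover satisfies
$$\operatorname{Vol}(W)>e^{-L}\rho^n\omega_n\ge\omega_n\exp\big(-\varepsilon n/2-C\sqrt{n/\ell}\big).$$
Since $\varepsilon n/2=\frac12\sqrt{n\ell}+O(\sqrt{n/\ell}\,\log\ell)$, Theorem 1 is proved. ∎

## 5. Borsuk's problem

Schramm [S] reduced the problem to a lower bound for the measure of the dual of a spherical set of diameter about $\pi/3$. It is known that an exponential improvement of that bound would improve the bound on $b(n)$; see [HPS]. The following lemma supplies one.

**Lemma 11.** *Let $\frac14\le s\le\frac12$. Let $A\subset S^{n-1}$ be compact and nonempty, with $\langle a,a'\rangle\ge s$ for all $a,a'\in A$. Then*
$$\mathbb P\big(\langle g,a\rangle<0\text{ for all }a\in A\big)\ge s^{n/4}e^{-C\sqrt n}.$$

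*Proof.* Put $t=\sqrt s$ and $\alpha=1/t-1$. The function $h(z)=\max_{a\in A}\langle z,a\rangle$ is convex and 1-Lipschitz. For almost every $z$ it is differentiable, with $\nabla h(z)\in A$ and $h(z)=\langle\nabla h(z),z\rangle$.

*Step 1: choosing the centre.* Let $m$ minimize $\mathbb Eh(g-m)$ over the ball $|m|\le\sqrt{\alpha n}$, and put $v(g)=\nabla h(g-m)$. The gradient of the minimized function at $m$ is $-\mathbb Ev$. So $m$ maximizes $\langle\mathbb Ev,\cdot\rangle$ over the ball, that is,
$$\langle\mathbb Ev,m\rangle=\sqrt{\alpha n}\,|\mathbb Ev|.\tag{3}$$

*Step 2: we show that $\mathbb Eh(g-m)\le0$.* Expand $v$ in Hermite polynomials, and let $w_j$ be the squared $L^2$ norm of its part of degree $j$. Then $\sum_j w_j=1$ and $w_0=|\mathbb Ev|^2$. By Cauchy–Schwarz,
$$w_1=\sum_{i,j}(\mathbb E\,v_ig_j)^2\ge\frac1n\big(\mathbb E\langle v,g\rangle\big)^2.\tag{4}$$
Let $g'=-tg+\sqrt{1-t^2}\,\tilde g$, where $\tilde g$ is an independent copy of $g$. Both $v(g)$ and $v(g')$ lie in $A$ almost surely. By Mehler's formula,
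$$t^2\le\mathbb E\langle v(g),v(g')\rangle=\sum_j(-t)^jw_j\le w_0-tw_1+t^2(1-w_0-w_1).$$
Thus $t(1+t)w_1\le(1-t^2)w_0$, which says that $w_1\le\alpha w_0$. With (3) and (4) this gives
$$\mathbb Eh(g-m)=\mathbb E\langle v,g\rangle-\langle\mathbb Ev,m\rangle\le\sqrt{nw_1}-\sqrt{\alpha nw_0}\le0 .$$

*Step 3: changing the measure.* By the Gaussian Poincaré inequality, $h(g-m)$ has variance at most 1. So $h(g-m)<2$ with probability at least $\frac34$. Fix $a_0\in A$ and put $m'=m+8a_0$. Then $h(z-m')\le h(z-m)-2$ for all $z$. The cone $\Omega=\{h<0\}$ therefore satisfies
$$\mathbb P(g-m'\in\Omega)\ge\tfrac34,\qquad\text{where }|m'|^2\le\alpha n+C\sqrt n .$$
Since $\Omega$ is a cone, $\mathbb P(g\in\Omega)=\mathbb P(g/\sqrt t\in\Omega)$. Comparing the densities of $g/\sqrt t$ and $g-m'$ gives
$$\mathbb P(g\in\Omega)=t^{n/2}\,\mathbb E\big[\mathbf 1_\Omega(g-m')\,e^{Z}\big],\qquad Z=\tfrac12|g|^2-\tfrac t2|g-m'|^2 .$$
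Because $t(1+\alpha)=1$, we have $\mathbb EZ\ge-C\sqrt n$. Also $\operatorname{Var}Z\le Cn$. So, for a larger $C$, we have $Z\ge-C\sqrt n$ with probability at least $\frac34$. Hence $\mathbb P(g\in\Omega)\ge\frac12t^{n/2}e^{-C\sqrt n}$. ∎

**Proof of Theorem 2.** This deduction follows Schramm [S]. Let $X$ have diameter 1. Passing to the closure, we may assume that $X$ is compact. Write $X$ as a union of at most $(Cn)^n$ compact pieces, each of diameter at most $1/n$. For each piece $P$ let
$$A_P=\{x-y:\ x\in P,\ y\in X,\ |x-y|=1\}.$$
This is a compact set of unit vectors of diameter at most $1+1/n$. Its inner products are therefore at least
$$s=1-\tfrac12(1+1/n)^2=\tfrac12-O(1/n).$$

Say that a vector $u$ *serves* $P$ if $\langle u,a\rangle<0$ for all $a\in A_P$. By Lemma 11, a Gaussian vector serves a given piece with probability at least $p=2^{-n/4}e^{-C\sqrt n}$. Take $M=\lceil n^2/p\rceil$ independent Gaussian vectors. The probability that some piece is not served is at most $(Cn)^ne^{-n^2}<1$. So there are $u_1,\dots,u_M$ that together serve all pieces.

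Let $X_j$ be the union of the pieces served by $u_j$. These compact sets cover $X$. If $x,y\in X_j$ had $|x-y|=1$, then both $\langle u_j,x-y\rangle$ and $\langle u_j,y-x\rangle$ would be negative, which is impossible. By compactness, $\operatorname{diam}X_j<1$. Hence $b(n)\le M=2^{n/4+O(\sqrt n)}$.

Finally, let $X$ have constant width 1, and let $a$ be an outer unit normal at a boundary point $x\in P$. Then $x-a\in X$, so $a\in A_P$. A vector serving $P$ thus has negative inner product with every outer normal at $x$, and so it illuminates $x$. ∎
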